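\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hs}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\nb}{\bar{\mathfrak n}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Symmetry breaking operators, jets and branching laws in real rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the restriction of every complementary series representation of a simple Lie group of real rank one to every connected reductive subgroup with a non-compact simple factor. We also decompose the tensor product of any two complementary series representations. In both cases the answer is that for the unitary principal series, together with finitely many complementary series indexed by normal jets along a submanifold of the boundary. For an arbitrary irreducible unitary representation, jets give the whole non-tempered part of the restriction. For the pair $(\Spin_0(n+1,1),\Spin_0(n,1))$,  $n\ge3$, we obtain explicit branching laws for the entire unitary dual.
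\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Symmetry breaking operators connect the conformal geometry of hypersurfaces with the representation theory of semisimple groups. The model case is Juhl's family of operators $C^\infty(S^n)\to C^\infty(S^{n-1})$, which intertwine principal series of the M\"obius groups of the sphere and of its equator \cite{J}. In flat coordinates $(x',r)$, one obtains them by composing the shift operators
\begin{equation}\label{shift}
S_\nu=r\Delta-2(\nu-1)\partial_r
\end{equation}
and restricting to $r=0$ \cite{Cl,JO}. Up to powers of $r$, each $S_\nu$ is the hyperbolic Laplacian plus a constant. So this theory brings together normal derivatives along the equator and harmonic analysis on its complement.

A principal motivation for these operators is the branching problem: how does an irreducible unitary representation decompose under a subgroup? For the unitary principal series, Mackey theory applies. The complementary series have a non-local scalar product, and the known complete answers rest on explicit spectral computations in special cases. We show that, in real rank one, normal derivatives and harmonic analysis on the complement always account for the whole restriction.

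Let $G$ be a connected simple Lie group of real rank one with finite center. Let $P=MAN$ be a minimal parabolic subgroup and $B=G/P$. We write $A=\{a_t\}$, where $a_t$ acts on $\mathfrak n$ with eigenvalues $e^t$ and possibly $e^{2t}$, and we let $e^{2\rho t}$ be the determinant of this action. For a finite-dimensional unitary representation $\sigma$ of $M$, let $I(\sigma,\nu)$ be the space of smooth functions $f:G\to V_\sigma$ with
\[
f(gma_tn)=e^{-(\rho-\nu)t}\sigma(m)^{-1}f(g).
\]
A \emph{complementary series} is an irreducible unitarizable $I(\sigma,\nu)$ with $\nu>0$. In branching laws, each symbol stands for the Hilbert completion.

Let $H\subsetneq G$ be a connected closed reductive subgroup with a non-compact simple factor. After conjugation, $H$ is stable under the Cartan involution and contains $A$. A subscript $H$ marks the corresponding objects for $H$, normalized by the same $a_t$. The space $\nb/\nb_H$ is graded by the weights $1$ and $2$. Let $\Pol_j$ be the $M_H$-module of polynomials of weight $j$ on it. We set
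\begin{equation}\label{nuj}
\nu_j=\nu-\rho+\rho_H-j,\qquad j\in\mathbb N_0 .
\end{equation}

\begin{thm}\label{T1}
For every complementary series $I(\sigma,\nu)$ of $G$,
\[
I(\sigma,\nu)|_H\;\simeq\; I(\sigma,0)|_H\;\oplus\bigoplus_{j:\ \nu_j>0} I_H(\sigma\otimes\Pol_j,\nu_j).
\]
Each irreducible $M_H$-summand of $\sigma\otimes\Pol_j$ contributes a complementary series of $H$.
\end{thm}

The first term is explicit. Let $K$ be the maximal compact subgroup of $G$, and let $\Sigma\subset B$ be the unit normal sphere of $H/K_H\subset G/K$ at the origin. By Mackey theory,
\[
I(\sigma,0)|_H\simeq\int^\oplus_{\widehat H}\tau\otimes\Hom_{K_H}\bigl(\tau,L^2(\Sigma,\sigma)\bigr)\,d\tau ,
\]
where $d\tau$ is the Plancherel measure of $H$.

The same method solves the Clebsch--Gordan problem for complementary series.

\begin{thm}\label{T2}
Let $I(\sigma',\nu')$ and $I(\sigma'',\nu'')$ be complementary series of $G$. Let $\Pol_j$ now denote the polynomials of weight $j$ on $\nb$. Then
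\begin{multline*}
I(\sigma',\nu')\otimes I(\sigma'',\nu'')\simeq \bigl(I(\sigma',0)\otimes I(\sigma'',0)\bigr)\\
\oplus\bigoplus_{0\le j<\nu'+\nu''-\rho}I(\sigma'\otimes\sigma''\otimes\Pol_j,\ \nu'+\nu''-\rho-j).
\end{multline*}
\end{thm}

The first term here is $L^2(G/MA,\sigma'\otimes\sigma'')$. Its decomposition is classical \cite{Ma}.

For $\nu>0$, let $J(\sigma,\nu)$ be the socle of $I(\sigma,\nu)$. Every non-tempered irreducible unitary representation is of this form with $\sigma$ irreducible. Consider those $f\in J(\sigma,\nu)$ which vanish to weighted order $j$ along $\Lambda=H/P_H\subset B$. Their leading Taylor coefficients at the base point form an $M_H$-submodule $W_j\subset\sigma\otimes\Pol_j$ (see Section~\ref{jets}), and $W_0=\sigma$.

\begin{thm}\label{T3}
If $J(\sigma,\nu)$ is irreducible and unitary, then
\[
J(\sigma,\nu)|_H\simeq\pi_0\oplus\bigoplus_{j:\ \nu_j>0}J_H(W_j,\nu_j)
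\]
with $\pi_0$ tempered.
\end{thm}

For the groups of conformal geometry we determine everything. Let $G=\Spin_0(n+1,1)$ and $H=\Spin_0(n,1)$, with $n\ge3$ and $m=\lfloor n/2\rfloor$. We identify irreducible representations of $M=\Spin(n)$ and $M_H=\Spin(n-1)$ with their highest weights. We write $\delta\prec\sigma$ if $\delta$ occurs in $\sigma$, that is, if the weights interlace. By \cite{Hi}, the non-trivial irreducible unitary representations of $G$ are the following.
\begin{enumerate}
\item[(a)] The irreducible unitary principal series $I(\sigma,i\mu)$, $\mu\in\R$.
\item[(b)] The complementary series. Here $\sigma$ is integral with exactly $p<n/2$ non-zero entries, and $0<\nu<n/2-p$.
\item[(c)] Their ends $E(\sigma)=J(\sigma,n/2-p)$, for $1\le p<n/2$.
\item[(d)] For odd $n$, the discrete series ($s>0$) and their limits ($s=0$) $\Pi^\pm(\sigma,s)\subset I(\sigma,-s)$. Here $s\in\frac12\mathbb N_0$ and $\sigma_m-s-\frac12\in\mathbb N_0$.
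\end{enumerate}
If $p=n/2$ and $\sigma_p>0$, we also put $E(\sigma)=I(\sigma,0)$. We use the same notation for $H$, with $n-1$ in place of $n$, and set
\[
L(\delta)=\int_{(0,\infty)}^\oplus I_H(\delta,i\mu)\,d\mu .
\]

\begin{thm}\label{T4}
In the four cases above, the restrictions to $H$ are
\begin{align*}
I(\sigma,i\mu)|_H&\simeq\bigoplus_{\delta\prec\sigma}\Bigl(2L(\delta)\oplus\bigoplus_{s}\bigl(\Pi_H^+(\delta,s)\oplus\Pi_H^-(\delta,s)\bigr)\Bigr),\tag{a}\\
I(\sigma,\nu)|_H&\simeq\bigoplus_{\delta\prec\sigma}\Bigl(2L(\delta)\oplus\bigoplus_{0\le j<\nu-\frac12}I_H(\delta,\nu-\tfrac12-j)\Bigr),\tag{b}\\
E(\sigma)|_H&\simeq\bigoplus_{\substack{\delta\prec\sigma\\ \delta_p=0}}\Bigl(2L(\delta)\oplus\bigoplus_{0\le j<\frac{n-1}2-p}I_H\bigl(\delta,\tfrac{n-1}2-p-j\bigr)\Bigr)\oplus\bigoplus_{\substack{\delta\prec\sigma\\ \delta_p>0}}E_H(\delta),\tag{c}\\
\Pi^\pm(\sigma,s)|_H&\simeq\bigoplus_{\substack{\delta\prec\sigma\\ |\delta_m|\ge s+\frac12}}L(\delta).\tag{d}
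\end{align*}
The inner sum in \textup{(a)} occurs only for even $n$. It runs over all $s>0$ with $|\sigma_m|-s-\frac12\in\mathbb N_0$.
\end{thm}

We compare these results with earlier work. The cases of $SL_2(\R)$ and $SL_2(\C)$ go back to Puk\'anszky, Naimark and Mukunda \cite{Pu,Na,Mu}. For Lorentz groups, scalar complementary series were treated in \cite{Bo,DM} and, for symmetric subgroups, by M\"ollers and Oshima \cite{MO}. Weiske \cite{W} treated the representations on differential forms, using the symmetry breaking operators of Kobayashi and Speh \cite{KS,KS2}. These two papers also give explicit Plancherel formulas, which we do not. For the other groups of rank one, the results known to us construct discrete summands without giving the full decomposition \cite{SZ,MOZ,Z1,Z2}. In Theorem~\ref{T4}, part (a) is Mackey theory, and (d) belongs to the much studied tempered case. The main content is (b) and (c) for arbitrary $\sigma$.

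Two ideas are borrowed. The use of traces on submanifolds to produce discrete summands is due to Neretin and Olshanski \cite{NO} and to Speh and Venkataramana \cite{SV}. The use of polar decomposition to identify continuous spectra is the restriction principle of \'Olafsson and \O rsted \cite{OO}. What we add is that these two mechanisms together are exhaustive. The key step, Proposition~\ref{cut}, uses only scaling and invariance, so no formula for the scalar product is needed.

Section~\ref{prel} collects the background, and Section~\ref{jets} contains the two estimates on jets. Theorems~\ref{T1}--\ref{T3} are proved in Section~\ref{main} and Theorem~\ref{T4} in Section~\ref{lor}. We end with examples and an open problem.

\section{Preliminaries}\label{prel}

\subsection{General notation}
We use the non-compact picture on the open cell $\bar N\subset B$. For $\ve=e^{-t}$, let $d_\ve x=a_txa_{-t}$ be the dilation of $\bar N$, and let $|x|$ be a homogeneous norm. The Haar measures of $\bar N$ and $\bar N_H$ scale by $\ve^{2\rho}$ and $\ve^{2\rho_H}$. The group $\bar N$ acts by left translations. For real $\nu$ and $f\in I(\sigma,\nu)$ we have
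\begin{equation}\label{scale}
\pi(a_t)f=\ve^{\nu-\rho}f\circ d_{1/\ve},\qquad |f(x)|\le C(1+|x|)^{2\nu-2\rho}.
\end{equation}
The sesquilinear pairing $(f,u)=\int_{\bar N}\langle f,u\rangle\,dx$ of $I(\sigma,\nu)$ with $I(\sigma,-\nu)$ is invariant.

We put $\Omega=B\setminus\Lambda$ and write $C_c^\infty(\Omega)$ for the sections with compact support in $\Omega$. We have $\Lambda\cap\bar N=\bar N_H$, and the $K_H$-translates of $\bar N$ cover $\Lambda$.

\subsection{Unitary structures}\label{unit}
We use the following standard facts \cite{Kn,Wa}. Let $\sigma$ be irreducible and $\nu>0$. Then $J(\sigma,\nu)$ is irreducible and non-tempered, and it determines $(\sigma,\nu)$. If it is unitary, then $\nu\le\rho$, and $\sigma$ is fixed by the Weyl group. Moreover, $J(\sigma,\nu)$ is then the image of the Knapp--Stein operator $T:I(\sigma,-\nu)\to I(\sigma,\nu)$, and the scalar product satisfies
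\begin{equation}\label{KS}
\langle f,Tu\rangle=(f,u).
\end{equation}
On $\bar N$, the operator $T$ is convolution with a kernel $k$ which is smooth away from the identity and homogeneous of degree $2\nu-2\rho$. On $K$, it is convolution with an integrable kernel, so it is bounded on $L^2(B,\sigma)$. By \eqref{KS}, the completion $\Hs$ of $J(\sigma,\nu)$ therefore embeds continuously and injectively into $L^2(B,\sigma)$.

By the Casselman--Wallach theorem, the smooth vectors of a unitary subrepresentation of a principal series are its smooth sections, with the same topology. A continuous invariant Hermitian form on $I(\sigma,\nu)$ can be written as $(f,Rf')$, with a continuous intertwining operator $R:I(\sigma,\nu)\to I(\sigma,-\nu)$.

\subsection{Products}\label{prod}
Theorem~\ref{T2} concerns the diagonal subgroup of a product. To treat it along with Theorem~\ref{T1}, we also allow the \emph{product case} $G=H\times H$, with $H$ simple. There
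\[
P=P_H\times P_H,\qquad \sigma=\sigma'\boxtimes\sigma'',\qquad \nu=\nu'+\nu'',\qquad \rho=2\rho_H,
\]
and $I(\sigma,\nu)$ denotes the smooth outer tensor product of two complementary series. The elements $a_t$, the group $\bar N_H$ and the submanifold $\Lambda$ are diagonal. The operators $T$ and $R$ are tensor products. The decay estimate in \eqref{scale} holds factor by factor, and hence holds as stated at bounded distance from $\bar N_H$. We shall use it only there.

\subsection{A comparison lemma}

\begin{lem}\label{polar}
Let an $H$-module $\mathcal D$ carry two invariant scalar products, with unitary completions $\Hs_1$ and $\Hs_2$. Suppose that some linear map from $\mathcal D$ to a Hausdorff topological vector space extends to continuous injections of both $\Hs_1$ and $\Hs_2$. Then $\Hs_1\simeq\Hs_2$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the closure of the diagonal of $\mathcal D$ in $\Hs_1\oplus\Hs_2$. The two components of an element of $\Gamma$ have the same image in the Hausdorff space. So both projections $\Gamma\to\Hs_i$ are injective. They are bounded intertwining operators with dense range, and their polar decompositions give $\Hs_1\simeq\Gamma\simeq\Hs_2$.
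\end{proof}

\section{Jets along the boundary}\label{jets}

This section applies to the product case as well. Let $\nu>0$, and let $l$ be the least $j\ge0$ with $\nu_j\le0$.

Elements of $U(\mathfrak g)$ act on functions on $G$ by differentiation from the right. Define
\[
\F_j=\{f\in I(\sigma,\nu): Xf|_H=0\text{ for all }X\in U(\nb)\text{ of weight}<j\}.
\]
These are $H$-submodules, and they are stable under multiplication by $C^\infty(B)$. Choose a graded $M_H$-invariant complement $\mathfrak q$ of $\nb_H$ in $\nb$. Then $x=y\exp q$, with $y\in\bar N_H$ and $q\in\mathfrak q$, gives coordinates on $\bar N$. By the Poincar\'e--Birkhoff--Witt theorem, $f\in\F_j$ if and only if, for each $h\in H$, the Taylor series of $q\mapsto f(h\exp q)$ has no terms of weight $<j$. Let $f_j(h)\in V_\sigma\otimes\Pol_j$ be the term of weight $j$. In this notation,
\[
W_j=\{f_j(e):f\in J(\sigma,\nu)\cap\F_j\}.
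\]

\begin{lem}\label{graded}
The map $f\mapsto f_j$ induces an isomorphism $\F_j/\F_{j+1}\simeq I_H(\sigma\otimes\Pol_j,\nu_j)$.
\end{lem}

\begin{proof}
The function $f_j$ is $M_H$-equivariant. Under right translation by $a_t$, it is multiplied by $e^{-(\rho-\nu+j)t}=e^{-(\rho_H-\nu_j)t}$.

Let $Y\in\mathfrak n_H$, and let $X\in U(\nb)$ have weight $j$. Modulo $U(\mathfrak g)\mathfrak n$, the product $YX$ is a sum of terms $X'X''$, where $X'\in U(\nb)$ has weight $<j$ and $X''\in U(\mathfrak m+\mathfrak a)$. Hence $YXf|_H=0$, and $f_j$ is right $N_H$-invariant.

The kernel of the map is $\F_{j+1}$. In the coordinates $(y,q)$, any compactly supported leading coefficient can be prescribed. A partition of unity then gives surjectivity.
\end{proof}

The jets with $\nu_j>0$ are continuous for the unitary norm.

\begin{prop}\label{trace}
Let $J(\sigma,\nu)$ be unitary. Let $X\in U(\nb)$ have weight $j<l$, and let $\psi\in C_c^\infty(\bar N_H,V_\sigma)$. Then the functional
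\begin{equation}\label{funct}
f\mapsto\int_{\bar N_H}\langle Xf(y),\psi(y)\rangle\,dy
\end{equation}
on $J(\sigma,\nu)$ is bounded for the unitary norm.
\end{prop}

\begin{proof}
We may take $X$ real. Choose a real $\phi\in C_c^\infty(\bar N)$ with integral $1$. Put $\phi_\ve=\ve^{-2\rho}\phi\circ d_{1/\ve}$ and
\[
u_\ve(x)=\int_{\bar N_H}(X^t\phi_\ve)(y^{-1}x)\,\psi(y)\,dy .
\]
Then $(f,u_\ve)$ converges to \eqref{funct} as $\ve\to0$. By \eqref{KS}, it suffices to bound
\[
(Tu_\ve,u_\ve)=\iint_{\bar N_H\times\bar N_H}\langle\kappa_\ve(z^{-1}y)\psi(z),\psi(y)\rangle\,dy\,dz,
\]
where
\[
\kappa_\ve(x)=\iint k(b^{-1}xa)\,X^t\phi_\ve(a)\,X^t\phi_\ve(b)\,da\,db .
\]
Let $\alpha=2(\rho-\nu+j)\ge0$. By homogeneity, $\kappa_\ve=\ve^{-\alpha}\kappa_1\circ d_{1/\ve}$. The function $\kappa_1$ is continuous. For large $x$, we integrate by parts in $a$ and in $b$. Each integration lowers the degree of $k$ by $j$, so $\kappa_1(x)=O(|x|^{-\alpha})$. Therefore
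\[
|\kappa_\ve(x)|\le C|x|^{-\alpha}
\]
uniformly in $\ve$. In the product case, we take $X$ and $\phi$ to be tensor products and argue in each factor. This gives the same bound on $\bar N_H$.

Finally, $\alpha=2\rho_H-2\nu_j<2\rho_H$, so $|x|^{-\alpha}$ is locally integrable on $\bar N_H$.
\end{proof}

The unitary norm does not detect the remaining jets. This includes the borderline case $\nu_l=0$.

\begin{prop}\label{cut}
Let $\langle\cdot,\cdot\rangle$ be any continuous $G$-invariant positive semi-definite form on $I(\sigma,\nu)$. Then $C_c^\infty(\Omega)$ is dense in $\F_l$ for the associated seminorm.
\end{prop}

\begin{proof}
Write the form as $(f,Rf')$. Let $\phi$ and $\phi'$ range over a bounded subset of $C_c^\infty(\bar N,V_\sigma)$. Applying \eqref{scale} to $R\phi'\in I(\sigma,-\nu)$ gives
\begin{equation}\label{decay}
|\langle\pi(y)\phi,\phi'\rangle|\le C(1+|y|)^{-2\rho-2\nu},\qquad y\in\bar N_H .
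\end{equation}
The right-hand side is integrable over $\bar N_H$.

By a partition of unity, we may assume that $f\in\F_l$ has compact support in $\bar N$. Let $\theta(y\exp q)=\theta_1(y)\theta_2(q)$, where $\theta_1$ and $\theta_2$ are test functions, $\int\theta_1=1$, and $\theta_2=1$ near $0$. The function
\[
\chi_\ve(x)=\ve^{-2\rho_H}\int_{\bar N_H}\theta\bigl(d_{1/\ve}(z^{-1}x)\bigr)\,dz
\]
equals $\theta_2(d_{1/\ve}q)$ at $x=y\exp q$. Hence $(1-\chi_\ve)f\in C_c^\infty(\Omega)$.

Since $f\in\F_l$, Taylor's formula shows that the functions
\[
\phi_{z,\ve}(x)=\ve^{-l}\theta(x)f(z\,d_\ve x),\qquad z\in\bar N_H,\ 0<\ve\le1,
\]
form a bounded subset of $C_c^\infty(\bar N,V_\sigma)$. They vanish for $z$ outside a fixed compact set. By \eqref{scale},
\[
\chi_\ve f=\ve^{\,l+\rho-\nu-2\rho_H}\int_{\bar N_H}\pi(za_t)\phi_{z,\ve}\,dz .
\]
Invariance and \eqref{decay} now give, with $z$ in that compact set,
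\begin{align*}
\langle\chi_\ve f,\chi_\ve f\rangle
&\le C\ve^{2(l+\rho-\nu-2\rho_H)}\iint\bigl(1+|z'^{-1}z|/\ve\bigr)^{-2\rho-2\nu}dz'\,dz\\
&\le C\ve^{2(l+\rho-\nu-\rho_H)}=C\ve^{-2\nu_l}\le C .
\end{align*}
For every smooth $f'$, dominated convergence gives $(\chi_\ve f,Rf')\to0$. So $\chi_\ve f\to0$ weakly in the Hilbert space defined by the form. Thus $f$ lies in the weak closure of the subspace $C_c^\infty(\Omega)$, which equals its norm closure.
\end{proof}

\section{Branching laws in real rank one}\label{main}

Let $J=J(\sigma,\nu)$ be unitary, with completion $\Hs$. Let $\Hs_0$ be the closure of $J\cap\F_l$ in $\Hs$. The next result also holds in the product case.

\begin{prop}\label{disc}
$\Hs|_H\simeq\Hs_0\oplus\bigoplus_{j<l}J_H(W_j,\nu_j)$. If $J=I(\sigma,\nu)$, then the $j$-th summand is the whole of $I_H(\sigma\otimes\Pol_j,\nu_j)$.
\end{prop}

\begin{proof}
By Proposition~\ref{trace} and $K_H$-invariance, $J\cap\Hs_0=J\cap\F_l$. So $J/(J\cap\F_l)$ embeds densely into $\Hs/\Hs_0$. By Lemma~\ref{graded}, it is admissible and of finite length. Hence it has the same $K_H$-finite vectors as $\Hs/\Hs_0$.

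Being unitary, this module is semisimple. It is therefore the direct sum of its graded pieces. The $j$-th piece is a semisimple submodule of $I_H(\sigma\otimes\Pol_j,\nu_j)$, so it lies in the socle. The modules $J_H(\delta,\nu_j)$ are pairwise inequivalent for irreducible $\delta$. Hence this piece equals $J_H(W,\nu_j)$ for some $M_H$-submodule $W$. Evaluation at $e$ shows that $W=W_j$.

If $J=I(\sigma,\nu)$, then the piece is the full induced representation, by Lemma~\ref{graded}.
\end{proof}

In the last case, each $I_H(\delta,\nu_j)$ with irreducible $\delta\subset\sigma\otimes\Pol_j$ is unitary and equal to its socle. So it is a complementary series.

\begin{proof}[Proof of Theorem~\ref{T3}]
It remains to show that $\Hs_0$ is tempered. Let $f=Tu\in J\cap\F_l$. The $K_H$-translates of $f$ are uniformly bounded on $\bar N$ by $C\min(1,|x|)^l$. Those of $u$ are uniformly bounded by $C(1+|x|)^{-2\rho-2\nu}$. For $h\in K_Ha_{-t}K_H$ with $t\ge0$, formulas \eqref{scale} and \eqref{KS} give
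\begin{align*}
|\langle\pi(h)f,f\rangle|&\le C\ve^{\rho-\nu}\int_{\bar N}\min(1,\ve|x|)^l(1+|x|)^{-2\rho-2\nu}dx\\
&\le C(1+t)\,\ve^{\rho-\nu+\min(l,2\nu)}.
\end{align*}
The exponent is at least $\rho_H$, because $\rho-\nu+l=\rho_H-\nu_l$ and $\rho+\nu>\rho_H$. Haar measure on $H$ grows like $e^{2\rho_Ht}dt$. So these matrix coefficients lie in $L^{2+\eta}(H)$ for every $\eta>0$. A unitary representation with a dense set of such vectors is tempered \cite{CHH}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Proposition~\ref{cut}, $\Hs_0$ is the closure of $C_c^\infty(\Omega)$. By Section~\ref{unit}, it embeds continuously and injectively into the distributions on $\Omega$.

Following the geodesic rays normal to $H/K_H$ identifies $\Omega$ with $H\times_{K_H}\Sigma$. So there is a smooth positive $H$-invariant function $\varrho$ on the preimage of $\Omega$ in $G$ with $\varrho(gma_tn)=e^t\varrho(g)$. Multiplication by $\varrho^{-\nu}$ identifies the compactly supported sections over $\Omega$ for the parameters $\nu$ and $0$, and it commutes with $H$.

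This gives a second invariant scalar product on $C_c^\infty(\Omega)$. Since $\Lambda$ is a null set, its completion is $I(\sigma,0)|_H$. This completion also embeds into the distributions on $\Omega$. By Lemma~\ref{polar}, $\Hs_0\simeq I(\sigma,0)|_H$. Now apply Proposition~\ref{disc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We use the product case of Section~\ref{prod}, so the simple group is now called $H$. We have $\nb/\nb_H\simeq\nb_H$ and $\nu_j=\nu'+\nu''-\rho_H-j$. By Propositions~\ref{cut} and~\ref{disc}, we only have to identify the closure $\Hs_0$ of $C_c^\infty(\Omega)$. Here $\Omega=H/M_HA$ is the complement of the diagonal.

Assume that $\nu'\le\nu''$, and put $b=\nu''-\nu'$. Then $0\le b<\rho_H$. Let $\mathcal L\ge0$ be the left-invariant and $M_H$-invariant sub-Laplacian of $\bar N_H$. We use the following result of Folland \cite{F}. The completion of $C_c^\infty(\bar N_H)$ for the norm $\|\mathcal L^{b/2}\phi\|_2$ embeds continuously and injectively into $L^q$, where $1/q=1/2-b/(2\rho_H)$, and $\mathcal L^{b/2}$ maps this completion onto $L^2$.

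Let $w\in K_H$ represent the non-trivial element of the Weyl group. For $f\in C_c^\infty(\Omega)$ and $h\in H$, define $f_h(x)=f(hw,hx)$. This is a test function on $\bar N_H$. It satisfies
\[
f_{hy}(x)=f_h(yx)\quad(y\in\bar N_H),\qquad f_{ha_t}=\ve^{-b}f_h\circ d_\ve .
\]
Put $\Phi(h)=(\mathcal L^{b/2}f_h)(e)$. Then $\Phi(ha_t)=\Phi(h)$, and $\Phi$ transforms under $M_H$ by $(\sigma')^w\otimes\sigma''\simeq\sigma'\otimes\sigma''$. So $f\mapsto\Phi$ is an intertwining operator into $L^2(H/M_HA,\sigma'\otimes\sigma'')$, and
\[
\|\Phi\|^2=\int_{K_H}\|\mathcal L^{b/2}f_k\|_2^2\,dk .
\]
The range is a module over the smooth functions on $K_H/M_H$, and it is dense in every fibre. Hence it is dense.

The completion of $C_c^\infty(\Omega)$ for this norm embeds into $L^2(K_H,L^q(\bar N_H))$, and therefore into the distributions on $\Omega$. The space $\Hs_0$ embeds into $L^2(B,\sigma)$. Lemma~\ref{polar} gives
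\[
\Hs_0\simeq L^2(H/M_HA,\sigma'\otimes\sigma'')\simeq I_H(\sigma',0)\otimes I_H(\sigma'',0).\qedhere
\]
\end{proof}

\section{The unitary dual of the Lorentz groups}\label{lor}

Now $G=\Spin_0(n+1,1)$ and $H=\Spin_0(n,1)$. The cell $\bar N=\R^n$ has coordinates $(x',r)$, with dual coordinates $\xi=(\xi',\eta)$. The equator $\Lambda$ is given by $r=0$, and $\Omega$ consists of two copies of hyperbolic space $\mathbb H^n$. We have $\Pol_j=\C r^j$ and $\nu_j=\nu-\frac12-j$.

\subsection{Background}\label{bgg}
The Plancherel theorem for vector bundles \cite{Ca} states that $L^2(\mathbb H^n,\sigma)$ is the sum of $\bigoplus_{\delta\prec\sigma}L(\delta)$ and of the discrete series containing the $K_H$-type $\sigma$. Discrete series occur only for even $n$. The representation $\Pi_H^\pm(\delta,s)$ contains $\sigma$ if and only if $\delta\prec\sigma$ and $\pm\sigma_m\ge s+\frac12$.

We also use the following facts on composition series and Bernstein--Gelfand--Gelfand (BGG) complexes \cite{Hi,Co,Le}. They concern the representations $\pi$ in this table, where $s>0$.
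\[
\begin{array}{c|c|c|c|c}
\pi&\tau&s&\nu&\Sc\\ \hline
E(\sigma)&(\sigma_1,\dots,\sigma_{p-1},0,\dots,0)&\frac n2-p+\sigma_p&\frac n2-p&\{\delta\prec\sigma:\delta_p=0\}\\[2pt]
\Pi^+\oplus\Pi^-&\sigma&s&-s&\{\delta\prec\sigma:|\delta_m|\ge s+\frac12\}
\end{array}
\]
\begin{enumerate}
\item[(i)] There is an intertwining operator $D:I(\tau,s)\to I(\sigma,\nu)$ with image $\pi$. On $\R^n$, it is a homogeneous differential operator $D(\partial)$ with constant coefficients, of order $d=s-\nu$.
\item[(ii)] In the first row, $I(\tau,s)$ is a non-split module of length two with quotient $E(\sigma)$. This also holds for $p=n/2$.
\item[(iii)] The operator $D$ lies between two operators $D'$ and $D''$ of a BGG complex. The symbol sequence is exact for $\xi\ne0$. If $D$ is the first operator of the complex, we put $D'=0$. The map $D(e_n)$ is an isomorphism on the $M_H$-types $\delta\in\Sc$ and vanishes on the others.
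\end{enumerate}
The reflection in the equator defines an automorphism of $G$ which fixes $H$ pointwise and interchanges $\Pi^+$ and $\Pi^-$. Hence
\begin{equation}\label{pm}
\Pi^+(\sigma,s)|_H\simeq\Pi^-(\sigma,s)|_H .
\end{equation}

\subsection{Proof of Theorem~\ref{T4}}
The restriction of $I(\sigma,i\mu)$ is the sum of the $L^2$-spaces of the two hemispheres. Their fibres are $\sigma$ and its mirror image. For even $n$ the mirror image is obtained by changing the sign of $\sigma_m$, and for odd $n$ it is $\sigma$ itself. This gives (a).

Part (b) follows from (a) and Theorem~\ref{T1}, because $\sigma_m=0$ for complementary series in even dimension. For $s=0$, part (d) follows from (a), \eqref{pm} and $I(\sigma,0)=\Pi^+\oplus\Pi^-$.

Now let $\pi$ be as in the table. Let $\Hs$ be its Hilbert space, and let $\Hs_\Omega$ be the closure of $DC_c^\infty(\Omega)$ in $\Hs$.

\smallskip
\emph{Step 1: an upper bound for $\Hs/\Hs_\Omega$.}
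We apply Proposition~\ref{cut} to the form $\langle Df,Df'\rangle$ on $I(\tau,s)$. It shows that $D\F_l\subset\Hs_\Omega$. So $\Hs/\Hs_\Omega$ is a unitary representation of finite length. It is the direct sum of the graded pieces coming from $\F_j/\F_{j+1}$, for $j<s-\frac12$.

Let $d'$ be the order of $D'$, and let $\varphi$ be a test function. The section $D'(r^{j+d'}\varphi)$ lies in $\F_j\cap\ker D$. Its leading coefficient is a non-zero multiple of $D'(e_n)\varphi(x',0)$. By (iii), such sections realize every summand $I_H(\delta,s-\frac12-j)$ with $\delta\notin\Sc$. Therefore $\Hs/\Hs_\Omega$ is a direct sum of irreducible constituents of semisimple quotients of the modules
\begin{equation}\label{list}
I_H(\delta,s-\tfrac12-j),\qquad\delta\in\Sc,\quad0\le j<s-\tfrac12,
\end{equation}
and each of these modules is used at most once.

\smallskip
\emph{Step 2: for discrete series, $\Hs=\Hs_\Omega$.}
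Here $n-1=2m$. Put $\lambda=s-\frac12-j>0$. The infinitesimal character of \eqref{list} is $(\delta_1+m-1,\dots,\delta_m,\lambda)$, up to the sign convention for $\lambda$. That of its Hermitian dual is obtained by replacing $\lambda$ with $-\lambda$.

All entries are non-zero, since $|\delta_m|\ge s+\frac12$. Their product is invariant under the Weyl group, which has type $D_{m+1}$. So the two infinitesimal characters differ, and \eqref{list} has no unitary constituent. Hence $\Hs=\Hs_\Omega$.

\smallskip
\emph{Step 3: $\Hs_\Omega\simeq\bigoplus_{\delta\in\Sc}2L(\delta)$.}
We first check that $\Hs$ embeds injectively into the distributions on $\Omega$. For $E(\sigma)$, this follows from Section~\ref{unit}.

For discrete series, $\Hs$ embeds into the distribution vectors of $I(\sigma,-s)$. The pairing with $f\in I(\sigma,s)$ factors through $D$. It therefore has the form $(f,v)=\langle Df,Cv\rangle$, where $C$ acts by a non-zero scalar on each of $\Pi^\pm$. If $v$ vanishes on $\Omega$, then $Cv\perp\Hs_\Omega$. So $v=0$ by Step~2.

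By Lemma~\ref{polar}, $\Hs_\Omega$ is equivalent to the closure of $DC_c^\infty(\Omega)$ in $L^2(\Omega,|r|^{-2\nu}dx'dr)$. The latter space consists of two copies of
\[
L^2(\mathbb H^n,\sigma)=\bigoplus_{\delta\prec\sigma}L(\delta).
\]
There are no discrete series here, because $n$ is odd or $\sigma_m=0$.

On the upper half-space, the $\delta$-component of the Fourier--Helgason transform is
\[
\widetilde f_\delta(z,h)=\int_{r>0}r^z\operatorname{pr}_\delta\bigl(\pi(h)^{-1}f\bigr)(x',r)\,dx'dr,\qquad\operatorname{Re}z=-\nu-\tfrac12 .
\]
Integration by parts gives
\[
\widetilde{(D\varphi)}_\delta(z,h)=(-1)^dz(z-1)\cdots(z-d+1)\,D(e_n)\,\widetilde\varphi_\delta(z-d,h).
\]
For $\delta\notin\Sc$ this vanishes. For $\delta\in\Sc$ and suitable $\varphi$ and $h$, it is an analytic function of $z$ which is not identically zero. Since $L^2(\mathbb H^n,\sigma)$ has multiplicity one, the closure of the range of $D$ is $\bigoplus_{\delta\in\Sc}L(\delta)$. The lower half-space gives the same result.

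Steps~2 and~3, together with \eqref{pm}, prove (d).

\smallskip
\emph{Step 4: the discrete part of $E(\sigma)$.}
Write the parameter in \eqref{list} as $\frac{n-1}2-p+a$, where $a=\sigma_p-j$. Each $\delta\in\Sc$ has exactly $p-1$ non-zero entries, and $\delta_{p-1}\ge\sigma_p$ if $p>1$.

If $a\le0$, then \eqref{list} is a complementary series. If $1\le a\le\sigma_p$, then fact (ii), applied to $H$, shows that its only non-zero semisimple quotient is
\[
E_H(\delta_1,\dots,\delta_{p-1},a,0,\dots,0).
\]
As $\delta$ and $a$ vary, these weights run once through all weights that interlace $\sigma$ and have positive $p$-th entry. So $\Hs/\Hs_\Omega$ is contained in the discrete sum displayed in (c). That sum has multiplicity one, and $\Hs_\Omega$ has no discrete spectrum. It therefore suffices to show that each summand occurs in $\Hs$.

Let $\delta\in\Sc$. The section $D(r^{j+d}\varphi)$ lies in $E(\sigma)\cap\F_j$. Its leading coefficient is a non-zero multiple of $D(e_n)\varphi(x',0)$. Hence $\delta\subset W_j$. By Theorem~\ref{T3}, all the complementary series in (c) occur.

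Now let $\delta\prec\sigma$ with $\delta_p>0$. If $2p<n-1$, then $\nu_0=\frac{n-1}2-p>0$. Since $W_0=\sigma$, Theorem~\ref{T3} shows that $J_H(\delta,\nu_0)=E_H(\delta)$ occurs.

There remains the borderline case $2p=n-1$. Here $\nu=\frac12$ and $E_H(\delta)=I_H(\delta,0)$, which is irreducible. The map $f\mapsto\operatorname{pr}_\delta f|_\Lambda$ intertwines $E(\sigma)$ with $I_H(\delta,0)$. It is non-zero, because the values of $E(\sigma)$ at a point fill $V_\sigma$. We prove that it is bounded.

The Fourier transform $\widehat k$ of the Knapp--Stein kernel is positive semi-definite and homogeneous of degree $-1$. Since $D''T=0$, fact (iii) shows that the range of $\widehat k(\xi)$ lies in the range of $D(\xi)$. Let $\Theta(\xi)$ be the orthogonal projection onto the range of $D(\xi)$. It is smooth for $\xi\ne0$ and homogeneous of degree $0$. Also $\Theta(\pm e_n)$ vanishes on $V_\delta$, because $\delta\notin\Sc$. So, for $v\in V_\delta$,
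\[
\langle\widehat k(\xi)v,v\rangle\le C|\xi|^{-1}|\Theta(\xi)v|^2\le C|\xi'|^2|\xi|^{-3}|v|^2 .
\]
Let $\psi\in C_c^\infty(\R^{n-1},V_\delta)$, and let $\phi_\ve\ge0$ be an approximate identity on $\R$. Put $u_\ve=\psi(x')\phi_\ve(r)$. Since $\int_\R|\xi'|^2|\xi|^{-3}d\eta=2$, we obtain $(Tu_\ve,u_\ve)\le C\|\psi\|_2^2$. By \eqref{KS},
\[
\Bigl|\int\langle f(x',0),\psi(x')\rangle\,dx'\Bigr|\le C\|f\|_{\Hs}\,\|\psi\|_2 .
\]
So the map is bounded, and $E_H(\delta)$ occurs. This proves (c). \qed

\section{Examples}

\begin{example}[Shift operators]
Take the Lorentz pair and $\sigma$ trivial. By \cite{Cl,JO}, the composition $S_{\nu-j+1}\cdots S_\nu$, followed by restriction to $\Lambda$, intertwines $I(1,\nu)$ with $I_H(1,\nu-\frac12-j)$ and has order $j$. By \eqref{shift}, its value on $r^j$ is
\[
(-1)^j\,j!\,(2\nu-2j)(2\nu-2j+1)\cdots(2\nu-j-1).
\]
This is non-zero for $j<\nu-\frac12$. So these compositions are, up to constants, the projections onto the discrete summands in Theorem~\ref{T4}(b). The remaining spectrum is that of the two hyperbolic hemispheres.
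\end{example}

\begin{example}[Complex hyperplanes]
Let $G=SU(n+1,1)$ and $H=S(U(n,1)\times U(1))$. Then $\rho-\rho_H=1$, and $\Pol_j$ is spanned by the monomials $z^a\bar z^b$ with $a+b=j$. Any complementary series restricts to $I(\sigma,0)|_H$ together with the representations
\[
I_H\bigl(\sigma\otimes\C z^a\bar z^b,\ \nu-1-a-b\bigr),\qquad a+b<\nu-1 .
\]
\end{example}

\begin{example}[Real forms]
Let $G=SU(n,1)$ and $H=SO_0(n,1)$ with $n\ge4$. Then $\rho-\rho_H=\frac{n+1}2$. The space $\nb/\nb_H$ is $\R^{n-1}$ in weight one plus $\R$ in weight two. Let $\mathcal Y_k$ be the harmonic polynomials of degree $k$ on $\R^{n-1}$. The non-tempered part of the spherical complementary series is
\[
\bigoplus_{k+2u<\nu-\frac{n+1}2}(u+1)\,I_H\bigl(\mathcal Y_k,\ \nu-\tfrac{n+1}2-k-2u\bigr).
\]
So non-spherical summands and higher multiplicities both occur.
\end{example}

\section{Epilogue}

Theorems~\ref{T1} and~\ref{T2} settle the complementary series for all groups of real rank one, and Theorem~\ref{T4} settles the whole unitary dual for the Lorentz pair. For the other non-tempered unitary representations of $SU(n,1)$, $Sp(n,1)$ and $F_{4(-20)}$, Theorem~\ref{T3} gives the non-tempered spectrum. We have not determined the tempered summand $\pi_0$ in those cases. Section~\ref{lor} suggests computing it from the BGG operators on $\Omega$. The new difficulty is that some of these representations, such as the holomorphic ones, have no non-zero vectors with compact support in $\Omega$.

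\end{document}
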